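# Asymptotic stability of harmonic maps on $\mathbb H^n$ with continuous boundary values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every harmonic map from $\mathbb H^n$, $n\ge2$, to a Cartan–Hadamard manifold which extends continuously to the sphere at infinity is asymptotically stable under the wave map equation. The harmonic map need not be small, symmetric or of finite energy, and no modulus of continuity is required. We also show that in this generality the global Strichartz estimates for the linearized magnetic wave equation can fail for every finite time exponent. They are replaced by a Morawetz estimate whose weight is built from the solution itself.

## 1 Introduction

Let $\mathcal N$ be a complete, simply connected manifold of nonpositive sectional curvature. By Avilés, Choi, Micallef [2], every continuous map $\partial_\infty\mathbb H^n\to\mathcal N$ is the boundary value of a unique harmonic map $Q:\mathbb H^n\to\mathcal N$. Each $Q$ is a stationary wave map on $\mathbb R\times\mathbb H^n$, and we ask whether all of them are asymptotically stable. Writing $u=\exp_Qv$ in an orthonormal frame turns the wave map equation into a nonlinear magnetic wave equation
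$$\partial_t^2v+Lv=F(x,v,\partial v),\qquad L=\nabla^*\nabla+V,\qquad (v,\partial_tv)|_{t=0}=(v_0,v_1).\tag{1.1}$$
Here $\nabla=d+A$ is the connection of $Q^*T\mathcal N$, $V\ge0$ is the curvature term of the Jacobi operator, and $F$ vanishes to second order in $(v,\partial v)$.

Wave maps on hyperbolic spaces were studied by Lawrie, Oh, Shahshahani, who treated equivariant harmonic maps on $\mathbb H^2$ [9, 10] and small data in dimensions $n\ge4$ [11]. Without symmetry, asymptotic stability of harmonic maps $\mathbb H^2\to\mathbb H^2$ was proved by Li, Ma, Zhao [14] for small energy and by Li [13] for large energy. For Schrödinger maps see Lawrie, Lührmann, Oh, Shahshahani [8]. The papers [13, 14] rest on Li's endpoint Strichartz estimates for magnetic wave equations [12]. They assume that $Q$ has bounded image and finite energy, and that $|dQ|$ decays exponentially. The last condition forces Hölder continuous boundary values. For $n\ge3$, finite energy forces $Q$ to be constant [18].

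For continuous boundary values $|dQ|$ tends to zero with no rate. What survives is a Carleson condition on $|dQ|^2$, which says that the electric and magnetic fields are integrable along geodesic rays on average. Conditions of this kind appear in elliptic theory [5], and averages over rays are used for Schrödinger operators on trees [4]. We show that this condition suffices for nonlinear stability.

**Theorem 1.1.** *Let $n\ge2$, and let $Q:\mathbb H^n\to\mathcal N$ be a harmonic map which extends to a continuous map $\mathbb H^n\cup\partial_\infty\mathbb H^n\to\mathcal N$. There is $\varepsilon_0=\varepsilon_0(Q)>0$ such that if*
$$\|v_0\|_{H^{6n+61}}+\|v_1\|_{H^{6n+60}}=\varepsilon\le\varepsilon_0,$$
*then the wave map $u=\exp_Qv$ exists for all time, $\|v\|_{C^1(\mathbb R\times\mathbb H^n)}\lesssim\varepsilon$, and*
$$\lim_{t\to\pm\infty}\ \sup_{x\in\mathbb H^n}\Big(d_{\mathcal N}(u(t,x),Q(x))+|\partial_tu(t,x)|\Big)=0.$$

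The second result shows that the estimates of [12] are false in this class, even with an arbitrary loss of derivatives.

**Theorem 1.2.** *There is a harmonic map $Q:\mathbb H^2\to\mathbb H^2$ as in Theorem 1.1 for which*
$$\|\cos(t\sqrt L)f\|_{L^p_tL^q_x}\le C\|f\|_{H^k},\qquad f\in C_c^\infty,$$
*fails for all $1\le p<\infty$, $1\le q\le\infty$, $k$ and $C$.*

**Remark 1.1.** The proof of Theorem 1.1 uses only that $Q$ has bounded image and satisfies (2.6) below. It therefore applies to the harmonic maps of [13, 14] as well.

**Remark 1.2.** We require many more derivatives of the perturbation than [13], where smallness is measured in $H^2\times H^1$. We have not optimized their number. We claim neither a rate of convergence nor scattering in the energy norm. Large perturbations and harmonic maps with unbounded image are not treated.

The main tool is the Morawetz estimate of Proposition 3.1, which holds with weights $(1+h)^{-\gamma}$ for a large class of superharmonic functions $h$. When $h$ is a majorant of the solution, the weight is small wherever the nonlinearity acts, and no integrability in time is needed. Together with a parametrix along horospherical beams, this gives uniform bounds on higher derivatives. It also shows that frequency-localized pieces of every limit of translates of $v$ lie in some $L^p$ with $p<2$. On such spaces $L-\omega^2$ is bounded below, uniformly down to the bottom of the spectrum (Proposition 3.2). This forces the limit to vanish.

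The scheme of asymptotic compactness followed by a Liouville theorem comes from Martel, Merle [16]; see also Tao [19]. Bounded subharmonic weights for Carleson measures are familiar from Uchiyama's lemma and Wolff's proof of the corona theorem [7]. Weights built from the function being estimated go back to Rubio de Francia [17]. The exclusion of eigenvalues follows the pattern of Froese, Herbst [6].

**Notation.** Put $\rho=\frac{n-1}2$, $P=\partial_t^2+L$, $D_t=-i\partial_t$ and $|z|_1=|z|+|\nabla z|$. The space-time gradient is $\partial$, and $B_R$ is the ball of radius $R$ about a fixed point $o$. The symbol $\iint$ denotes integration over $\mathbb R\times\mathbb H^n$. Constants may depend on $Q$.

## 2 Preliminaries

A *chart* is an upper half-space model with coordinates $\xi\in\mathbb R^{n-1}$ and $y=e^{-r}$. Put $\partial_j=y\,\partial_{\xi_j}$. Then
$$dx=e^{2\rho r}d\xi\,dr,\qquad \Delta=\partial_r^2+2\rho\,\partial_r+\textstyle\sum_j\partial_j^2,\qquad[\partial_r,\partial_j]=-\partial_j .$$
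Under the substitution $z=e^{-\rho r}w$, the measure $|z|^2dx$ becomes $|w|^2d\xi dr$, and $P$ becomes
$$\partial_t^2+\rho^2-\nabla_r^2-\textstyle\sum_j\nabla_j^2+V.\tag{2.1}$$

The radial kernels $k_a=(\cosh d(x,x'))^{-a}$ satisfy $|\nabla^jk_a|\lesssim k_a$ and
$$\Delta k_a=a(a-2\rho)k_a-a(a+1)k_{a+2},\qquad k_a*y^\sigma\lesssim y^\sigma\ \text{ if }|\sigma-\rho|<a-\rho.\tag{2.2}$$
By Schur's test, convolution with $k_{3\rho/2}$ is bounded on $L^3$. We also use the Kunze–Stein inequality [1, Lemma 5.1] and the Poincaré–Sobolev inequality [15]:
$$\|k_{3\rho/4}*f\|_{L^3}\lesssim\|f\|_{L^{3/2}},\qquad \|f\|_{L^{q_0}}^2\lesssim\int|df|^2-\rho^2|f|^2,\quad q_0=2+\tfrac2n.\tag{2.3}$$

For functions on $\mathbb R\times\mathbb H^n$ define
$$[f]_j(t,x)=\|f\|_{H^j((t-1,t+1)\times B(x,1))},\qquad\|f\|_{j,q}=\sup_t\big\|[f]_j(t,\cdot)\big\|_{L^q}.$$
Changing the size of the cell gives equivalent norms, so in pointwise inequalities we allow larger cells on the right. These norms decrease in $q$ up to constants, and they interpolate in $j$. Moreover $\|f\|_{0,3}\lesssim\|f\|_{L_t^\infty L_x^q}$ for $2\le q\le3$.

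The *spectrum* of a function is the support of its Fourier transform in $t$. A multiplier $\beta$ is *adapted* to an interval $J$ if it is supported in $J$ and $|\beta^{(j)}|\lesssim_j|J|^{-j}$. We write $f_\beta=\beta(D_t)f$. Adapted multipliers have kernels bounded in $L^1(\mathbb R)$.

For a function $Y$ on $\mathbb H^n$ let $Y^*(x)=\sup_{B(x,1)}|Y|$, and define the Carleson norm
$$\|Y\|_{\mathcal C}=\|k_{2\rho}*Y^*\|_{L^\infty}\sim\sup_I\frac1{|I|}\int_I\int_{y<{\rm side}(I)}Y^*\,dr\,d\xi.\tag{2.4}$$
The supremum is over cubes in any one chart. The equivalence is the standard one, obtained by decomposing into dyadic annuli (compare [7, Chapter VI]). For a fixed cube $I$ and any integer $M$,
$$\int_I\Big(\int_{-4}^\infty Y^*dr\Big)^Md\xi\lesssim_{M,I}\|Y\|_{\mathcal C}^M.\tag{2.5}$$
To see this, bound the inner integral by a sum over the dyadic cubes containing $\xi$. Expand the power as a sum over nested chains, and apply (2.4) starting from the smallest cube.

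**Lemma 2.1.** *There is $c_0=c_0(n)>0$ such that, if $\|Y\|_{\mathcal C}\le c_0$, then some smooth $\varphi$ satisfies*
$$0\le\varphi\le1,\qquad|Y|+|\nabla\varphi|^2+|\nabla^2\varphi|^2\lesssim-\Delta\varphi\lesssim1.$$

*Proof.* Put $\|f\|_*=\|k_{2\rho}*|f|\|_\infty$ and $\varphi_f=k_{2\rho}*f$. Then $\|\varphi_f\|_{C^2}\lesssim\|f\|_*$ and $-\Delta\varphi_f=n(n-1)k_{2\rho+2}*f$. Since $k_{2\rho+2}\in L^1$ and radial convolutions commute, $\|\Delta\varphi_f\|_*\lesssim\|f\|_*$.

Integrate the identity $2|\nabla\varphi_f|^2=\Delta\varphi_f^2-2\varphi_f\Delta\varphi_f$ against $k_{2\rho}$ over large balls. By Green's formula, $\||\nabla\varphi_f|^2\|_*\lesssim\|f\|_*^2$. By Cauchy–Schwarz, the map $f\mapsto Y^*+|\nabla\varphi_f|^2$ is then a contraction on $\{\|f\|_*\le2c_0\}$.

Let $f\ge0$ be its fixed point and $\varphi=\varphi_f$. Then
$$-\Delta\varphi(x)\gtrsim\int_{B(x,1)}f\gtrsim|Y(x)|+\int_{B(x,1)}|\nabla\varphi|^2,\qquad\|\Delta\varphi\|_{C^1(B(x,1))}\lesssim-\Delta\varphi(x)\lesssim1.$$
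Interior elliptic estimates finish the proof. ∎

We trivialize $Q^*T\mathcal N$ by pulling back a global orthonormal frame of $\mathcal N$. Let $\Omega$ be the curvature of $\nabla$.

**Lemma 2.2.** *The coefficients $A,V$ are bounded with all derivatives, and the first order operator $W=L+\Delta$ has coefficients tending to zero at infinity. There is $Y\ge0$ such that*
$$|\nabla^jV|+|\nabla^j\Omega|\lesssim_jY,\qquad\|Y\|_{\mathcal C}<\infty,\qquad\lim_{R\to\infty}\|1_{B_R^c}Y\|_{\mathcal C}=0.$$

*Proof.* Fix $x$. The function $\phi=d_{\mathcal N}(Q,Q(x))^2$ is continuous up to the boundary, vanishes at $x$, and satisfies $\Delta\phi\ge2|dQ|^2$. Green's function is $\gtrsim k_{2\rho}$. The Riesz decomposition therefore bounds $k_{2\rho}*|dQ|^2(x)$ by a multiple of the Poisson integral of $\phi$ at $x$. By uniform continuity of the boundary values,
$$k_{2\rho}*|dQ|^2\ \text{ is bounded and tends to zero at infinity.}\tag{2.6}$$

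Let $Y(x)=\int_{B(x,1)}|dQ|^2$. It is bounded and tends to zero. Bochner's inequality $\Delta|dQ|^2\ge-2(n-1)|dQ|^2$, the mean value inequality and Schauder estimates give $|\nabla^jdQ|^2\lesssim_jY$. The pointwise claims follow, because $A$ is linear in $dQ$ while $V$ and $\Omega$ are quadratic.

Finally, $Y^*\le Y_2:=1_{B_2}*|dQ|^2$. The continuous functions $k_{2\rho}*(1_{B_R^c}Y_2)$ vanish at infinity by (2.6), and they decrease to zero as $R\to\infty$. The convergence is uniform by Dini's theorem. ∎

It follows also that $F$ has bounded derivatives of all orders for $|v|+|\partial v|\le1$, uniformly in $x$. The linear flow is bounded on each $H^{j+1}\times H^j$, since $L\ge\rho^2$ and $\|L^{j/2}f\|_2\sim\|f\|_{H^j}$.

Consider the density $\frac12(|\partial_tu|^2+|du|^2-|dQ|^2)-\langle dQ,\nabla v\rangle$. Its time derivative is the divergence of $\langle\partial_tu,du\rangle-\langle\partial_tv,dQ\rangle=O(|\partial_tv||v|_1)$, so its integral is conserved. By the second variation formula the density equals
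$$\tfrac12\big(|\partial_tv|^2+|\nabla v|^2+\langle Vv,v\rangle\big)+O\big(|v|(|v|^2+|\partial v|^2)\big).$$
Hence, as long as $v$ is small in $C^1$,
$$\|v(t)\|_{H^1}+\|\partial_tv(t)\|_{L^2}\lesssim\varepsilon.\tag{2.7}$$

## 3 Proof of Theorem 1.1

Sections 3.1 and 3.2 use only the conclusions of Lemma 2.2. In particular they apply to $L=-\Delta$.

### 3.1 Morawetz estimates with superharmonic weights

Fix small constants $c_2\ll c_1\ll1$ depending on $n$. For $\omega>\rho$ put
$$J_\omega=\{\tau:|\tau-\omega|\le c_1(\omega-\rho)\},\qquad\gamma=\gamma_\omega=c_2\omega^{-2},\qquad\eta=c_2(1-\rho/\omega)^{1/2}.$$
Call $h(t,x)>0$ *admissible* if
$$-\Delta h\ge\tfrac34\rho^2h,\quad|\nabla h|+|\nabla^2h|\le C_0h,\quad|\partial_th|+|\partial_t\nabla h|\le\eta h,\quad h(t',x)\le e^{\eta|t-t'|^{1/2}}h(t,x).$$
Here $C_0=C_0(n)$ is chosen so that $k_{3\rho/2}$ satisfies the second condition.

**Proposition 3.1.** *Let $h$ be admissible, $g=(1+h)^{-\gamma}$, and let $Z\ge0$ satisfy $\|Z\|_{\mathcal C}\le1$. If $z\in L_t^\infty H^2$ has spectrum in $J_\omega$, then*
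$$\iint g\Big(Z+\frac h{1+h}\Big)|z|_1^2\le C_\omega\Big(\mathcal B+\iint g|Pz||z|_1+\iint_{\mathbb R\times B_{R_\omega}}g|z|_1^2\Big),\tag{3.1}$$
*where $\mathcal B=\limsup_{|t|\to\infty}\int g|\partial_tz||z|_1dx$. The constants $C_\omega,R_\omega$ do not depend on $h,Z,z$. There is $\omega_1$ such that for $\omega\ge\omega_1$ the last term can be omitted and $C_\omega\lesssim\omega^2$.*

*Proof.* **Step 1. The weight.** Let $D=\omega^2-\rho^2$ and $\sigma=c_3\gamma D$, with $c_3$ small depending on $L$. Choose $R$ with $\|1_{B_R^c}Y\|_{\mathcal C}\le c_0\sigma/2$. For $\omega\ge2\rho$, $R$ can be taken independent of $\omega$.

Apply Lemma 2.1 to $\sigma^{-1}1_{B_R^c}Y+c_0Z/2$, and put
$$H=1+\varphi+h,\qquad\mu=(h-\Delta\varphi)/H.$$
As $H\sim1+h$, we may replace $g$ by $H^{-\gamma}$. We have $Z+\frac h{1+h}\lesssim\mu\lesssim1$, and $Y\lesssim\sigma\mu$ outside $B_R$. Since $\Delta g=\gamma g\,(-\Delta H/H+(1+\gamma)|\nabla\log H|^2)$,
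$$\Delta g\sim\gamma g\mu,\qquad|\nabla g|+|\nabla^2g|\lesssim\gamma g\mu^{1/2},\qquad|\partial_tg|+|\partial_t\nabla g|\lesssim\eta\gamma g\mu.\tag{3.2}$$

Fix a chart centered at $o$, and define
$$\psi=2+\tanh(r/8),\qquad\tilde g=\psi g,\qquad G=2\rho\tilde g+\partial_r\tilde g,\qquad M=g(\gamma\mu+\psi').$$
Because $\psi'\le\frac18$ and $|\psi''|\le\psi'/4$, (3.2) gives
$$\partial_rG=\Delta\tilde g-\textstyle\sum_j\partial_j^2\tilde g,\qquad\Delta\tilde g\sim M,\qquad2G-\Delta\tilde g\sim g.\tag{3.3}$$

**Step 2. Use of the spectrum.** Let $z=e^{-\rho r}w$ and $Pz=e^{-\rho r}f$. Write $w_t,w_r,w_j$ for the covariant derivatives of $w$, and $w_\parallel=(w_j)_j$. For the rest of this proof, $\int$ denotes integration against $\zeta(t)\,dt\,d\xi\,dr$, where $\zeta=(1+|t|/T')^{-2}$ and $T'$ is large. All these integrals are finite.

Between times $t$ and $t'$, the weight $\zeta M$ changes by a factor of at most $e^{4\eta|t-t'|^{1/2}}$. Let $\delta=c_1(\omega-\rho)$, so that $\eta\ll\delta^{1/2}$. Using a Gevrey cutoff, write $(D_t-\omega)w=K*w$ with $|K(t)|\lesssim\delta^2e^{-|\delta t|^{1/2}}$. Minkowski's inequality gives $\int M|(D_t-\omega)^jw|^2\lesssim\delta^{2j}\int M|w|^2$ for $j=1,2$. Hence, for small $c_1$,
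$$\begin{gathered}\int M|w_t|^2\lesssim\omega^2\int M|w|^2,\qquad\int M|w_{tt}+\rho^2w|^2\lesssim D^2\int M|w|^2,\\ \int\Delta\tilde g\,(|w_t|^2-\rho^2|w|^2)\gtrsim D\int M|w|^2.\end{gathered}\tag{3.4}$$

**Step 3. The multiplier identity.** Inner products in this step are real parts. Set
$$e=|w_r|^2+|w_t|^2-\rho^2|w|^2-|w_\parallel|^2-\langle Vw,w\rangle.$$
Multiply (2.1) by $-2w_r$, and use $\nabla_jw_r=\nabla_rw_j+w_j+O(Y|w|)$. This gives
$$\partial_re-2\partial_t\langle w_t,w_r\rangle+2\sum_j\partial_j\langle w_j,w_r\rangle-2|w_\parallel|^2=-2\langle f,w_r\rangle+O\big(Y|w|(|w|+|w_\parallel|)\big).$$
Integrate against $-G$. By (3.3), the term $\partial_re$ contributes $\int\Delta\tilde g\,e+\sum_j\int\partial_j\tilde g\,\partial_je$, where
$$\partial_je=2\langle w_r,\nabla_rw_j+w_j\rangle+2\langle w_t,\partial_tw_j\rangle-2\rho^2\langle w,w_j\rangle-\partial_j|w_\parallel|^2+O\big(Y|w|(|w|+|w_r|+|w_\parallel|)\big).$$

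In the integral of $\partial_j\tilde g\,\partial_je$, move $\nabla_r$ and $\partial_t$ off $w_j$, and substitute
$$\nabla_rw_r=w_{tt}+\rho^2w-\textstyle\sum_i\nabla_iw_i+Vw-f.$$
The terms containing $w_{tt}$ or $\rho^2w$ combine to $-4\,\partial_j\tilde g\,\langle w_{tt}+\rho^2w,w_j\rangle$. The terms $\partial_j|w_\parallel|^2$ and $\sum_i\langle\nabla_iw_i,w_j\rangle$ are tangential divergences of quadratic expressions in $w_\parallel$, up to $O(Y|w||w_\parallel|)$. We integrate them by parts once more. Using (3.2), we arrive at
$$\begin{aligned}\int\Delta\tilde g\,e+2G|w_\parallel|^2\lesssim{}&\int\gamma g\mu^{1/2}|w_\parallel|\big(|w_{tt}+\rho^2w|+\eta|w_t|+|w_r|+|w_\parallel|\big)+\int\eta M|w_t||w_r|\\&+\int gY|w|\big(|w|+|w_\parallel|+\gamma|w_r|\big)+\int g\Big(|f|+\frac{|\zeta'|}\zeta|w_t|\Big)\big(|w_r|+|w_\parallel|\big).\end{aligned}\tag{3.5}$$

**Step 4. Absorption.** By (3.3) and (3.4), the left side of (3.5) is at least $c\,\mathcal I-C\int gY|w|^2$, where
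$$\mathcal I=\int M(D|w|^2+|w_r|^2)+g|w_\parallel|^2.$$
We have $\gamma D\le c_2$ and $\eta^2\omega^2\le c_2^2D$. By Cauchy–Schwarz and (3.4), the first line on the right of (3.5) is $O(c_2^{1/2}\mathcal I)$.

The terms with $Y$ are bounded by a small multiple of $\mathcal I$ plus $C\int gY(|w|^2+\gamma^2|w_r|^2)$. Outside $B_R$ we have $gY\lesssim c_3DM$, so this part is absorbed. The part inside $B_R$ is bounded by the last term of (3.1). For large $\omega$ it is absorbed too, because $M\gtrsim_Rg$ on $B_R$, while $D\to\infty$ and $\gamma\to0$.

Let $T'\to\infty$. The term with $\zeta'$ contributes $O(\mathcal B)$. The limit of $\mathcal I$ dominates $c\gamma\min(D,1)$ times the left side of (3.1). ∎

We now describe the weights to be used. Let $v\not\equiv0$ satisfy $\mathcal A=\|v\|_{n+1,3}<\infty$. Put $T=C(\gamma\eta)^{-2}$, so that $T\sim\omega^4$ for large $\omega$, and define
$$h_0(t)=\int_{\mathbb R}\Big\langle\frac{t-t'}T\Big\rangle^{-2}k_{3\rho/2}*[v]_{n+1}(t')\,dt'.$$
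Then $|v|+|\partial v|\lesssim h_0$ and $\|h_0(t)\|_{L^3\cap L^\infty}\lesssim T\mathcal A$. Also $h_0(t')\le(1+|t-t'|/T)^2h_0(t)$. Therefore, if $|f|\lesssim|v|^2+|\partial v|^2$ and $\beta\in C_c^\infty(J_\omega)$, then
$$|v_\beta|+|\partial v_\beta|\lesssim h_0,\qquad|f_\beta|\lesssim h_0^2.\tag{3.6}$$
The constants are uniform when $\beta$ is adapted to an interval of length $\sim|J_\omega|$.

Given $\nu>0$ and times $t_1,\dots,t_N$, set
$$\Theta(t)=\sum_{j=1}^N\Big\langle\frac{t-t_j}T\Big\rangle^{-2},\qquad h=\nu^{-1}\Theta^{-1/\gamma}h_0.\tag{3.7}$$
By (2.2) and the inequality $\log(1+a)\le a^{1/2}$, this $h$ is admissible. It satisfies $g\le\nu^\gamma\Theta h_0^{-\gamma}$.

### 3.2 A lower bound in $L^p$ for $p<2$

**Proposition 3.2.** *Let $0<\frac1p-\frac12<\frac1n$ and $\Lambda<\infty$. For $\rho\le\omega\le\Lambda$ and $U\in W^{2,p}$,*
$$\|U\|_{W^{2,p}}\le C_{p,\Lambda}\|(L-\omega^2)U\|_{L^p}.$$

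*Proof.* **Step 1. The free operator.** Let $H_0=-\Delta-\rho^2$, $\lambda^2=\omega^2-\rho^2$ and $E_N=y^{-N}(H_0-\lambda^2)y^N$. In the variables of (2.1), $E_N=S+2N\partial_r$ with $S=H_0-\lambda^2-N^2$. Since $[S,\partial_r]=-2\sum_j\partial_j^2$,
$$E_{-N}E_N=S^2-4N^2\partial_r^2-4N\textstyle\sum_j\partial_j^2.\tag{3.8}$$
For $N=1$ this factors:
$$E_{-1}E_1=(H_0-\lambda^2-1)^2+4H_0=\big(H_0-(\lambda+i)^2\big)\big(H_0-(\lambda-i)^2\big).$$

Let $R_\pm$ be the inverses of the two factors. Their kernels, and the gradients of these kernels, are $O((1+d^{1-n})e^{-(\rho+1)d})$ for bounded $\lambda$. This follows from their expression by Legendre functions [3]. Thus
$$\mathcal R=yR_+R_-E_{-1}y^{-1}$$
is a left inverse of $H_0-\lambda^2$. Here $R_-E_{-1}$ is the identity plus an operator with the same kernel bound.

Apply Schur's test with (2.2), taking $\sigma=2\rho/p-1$ and $\sigma=2\rho/p'+1$. Both satisfy $|\sigma-\rho|<1$. Hence $\mathcal R:L^p\to W^{1,p}$ is bounded. So is $\mathcal R:yL^2\to yH^1$, by the $L^2$ bounds for $R_\pm$.

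**Step 2. Reduction to eigenfunctions.** Split $W=W_0+W_\infty$, where $W_0$ has compactly supported coefficients and $W_\infty$ has small ones. Step 1 and elliptic regularity give
$$\|U\|_{W^{2,p}}\lesssim\|(L-\omega^2)U\|_{L^p}+\|W_0U\|_{L^p}.$$
The last term is compact. If the proposition failed, there would be a nonzero $U\in W^{2,p}$ and $\omega\in[\rho,\Lambda]$ with $LU=\omega^2U$. Then
$$(1+\mathcal RW_\infty)U=-\mathcal RW_0U,\qquad W_0U\in L^p\cap yL^2.$$
The Neumann series converges in both $W^{1,p}$ and $yH^1$. Hence $y^{-1}U\in H^1$.

**Step 3. Absence of eigenfunctions.** Since $E_N^*=E_{-N}$, (3.8) gives $\|E_Nw\|_2^2\ge4N\langle H_0w,w\rangle$ for $N\ge1$. Also
$$(N^2+\lambda^2)\|w\|_2^2=\langle H_0w,w\rangle-\operatorname{Re}\langle E_Nw,w\rangle.$$
Therefore
$$N^{1/2}\big(N\|w\|_2+\|\nabla w\|_2\big)\lesssim\|E_Nw\|_2,\qquad w\in H^2.\tag{3.9}$$

Suppose $y^{-N}U\in H^1$, and hence $y^{-N}U\in H^2$. Apply (3.9) to $w=(\nu+y)^{-\delta}y^{-N}U$. The commutator with $(\nu+y)^{-\delta}$ is $O(\delta(N|w|+|\nabla w|))$. It is absorbed for a small $\delta$ independent of $N$, and so is the contribution of $W_\infty$. The contribution of $W_0$ stays bounded as $\nu\to0$. Thus $y^{-N-\delta}U\in H^1$.

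By induction, $y^{-N}U\in H^2$ for arbitrarily large $N$. For such $N$, (3.9) absorbs all of $W$, and $U=0$. ∎

### 3.3 Uniform bounds

Fix $s=5n+60$, so that the data lie in $H^{s+n+1}\times H^{s+n}$. Let $\kappa_0$ be smooth, with $\kappa_0=0$ for $t\le-1$ and $\kappa_0=1$ for $t\ge0$. By time reversal it suffices to treat $t\to+\infty$, so we may replace $F$ by $\kappa_0F$.

**Proposition 3.3.** *For small $\varepsilon$, the solution of $Pv=\kappa_0F$ is global, satisfies (2.7), and $\|v\|_{s,3}\lesssim\varepsilon$.*

*Proof.* **Step 1. The bootstrap.** For $t_*\ge0$ put $\kappa=\kappa_0(t)\kappa_0(t_*-t)$, and solve $Pv=\kappa F$ with the given data. The equation is linear outside $[-1,t_*+1]$. A $C^1$ bound propagates Sobolev regularity on finite intervals, and $X=\|v\|_{s,3}$ depends continuously on $t_*$. For $t_*=0$ we have $X\lesssim\varepsilon$. It therefore suffices to prove, uniformly in $t_*$, that
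$$X\le\varepsilon^{1/2}\quad\text{implies}\quad X\lesssim\varepsilon.$$
Under this hypothesis (2.7) holds for all $t$. Indeed, the energy changes by a bounded factor on the two unit intervals where $\kappa$ varies.

Let $v_{\rm lin}$ be the linear solution equal to $v$ for $t\le-1$. Put $\tilde v=v-v_{\rm lin}$ and $z=\partial_t^s\tilde v$. The operators $P$ and $\partial_t^s$ have no common characteristic direction, so
$$[v]_s\lesssim[\partial_t^sv]_0+[Pv]_{s-2}+[v]_{s-1}.$$
Also $[\kappa F]_{s-1}\lesssim[v]_s^2$. By interpolation, $X\lesssim\|z\|_{0,3}+\varepsilon$.

Expand $\partial_t^{s+n}(\kappa F)$. In a term where at least $s$ derivatives fall on one factor $(v,\partial v)$, split $v=\tilde v+v_{\rm lin}$ in that factor, and write the part with $\tilde v$ in divergence form. This gives
$$\partial_t^nPz=\sum_{j=0}^n\partial_t^j\big(B_j\cdot(z,\partial z)\big)+f.\tag{3.10}$$
Put $l_0=3n+3$. Since $F$ vanishes to second order, Sobolev embedding bounds the $C^{l_0+1}$ norm of $B_j$ on a cell by $C[v]_s$. It also gives $[f]_0\lesssim[v]_s^2+[v]_s[v_{\rm lin}]_{s+n+1}$. In particular $\|f\|_{0,3/2}\lesssim\varepsilon$.

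**Step 2. Beam coefficients.** Write
$$|||\chi|||_l=\sum_{|\alpha|\le l}\sup_x\|\partial^\alpha\chi(\cdot,x)\|_{L^2_t}.$$
For $\omega\ge\omega_1$ define
$$b_\omega(t_0,x_0)=\sup|\langle z,e_\omega\chi\rangle|,\qquad e_\omega=e^{i\omega(t+r)-\rho r}.$$
The pairing is over space-time. The supremum runs over all charts in which $x_0$ has $(\xi,r)=(0,0)$, and over all $\chi$ supported in $\{|t-t_0|\le2,\ d(x,x_0)\le2\}$ with $|||\chi|||_{l_0}\le1$. Clearly $b_\omega\lesssim[z]_0$. We claim that
$$\|b_\omega\|_{L_t^\infty L_x^3}\lesssim\omega^{-n-1}(\|z\|_{0,3}+\varepsilon).\tag{3.11}$$

Mollify $\chi$ at scale $\omega^{-1/3}$, using a compactly supported kernel with sufficiently many vanishing moments. The result $\chi^\flat$ satisfies
$$|||\chi-\chi^\flat|||_0\lesssim\omega^{-n-1},\qquad|||\chi^\flat|||_l\lesssim\omega^{(l-l_0)_+/3}.$$
Lemma 5.1, translated to $(t_0,x_0)$, gives $P\Phi=e_\omega\chi^\flat+E_1+E_2$. Its parameter $N$ will be fixed in Step 3. Since $z=0$ for $t\le-1$, part (iv) of that lemma justifies
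$$\langle z,e_\omega\chi^\flat\rangle=(-1)^n\langle\partial_t^nPz,\partial_t^{-n}\Phi\rangle-\langle z,E_1+E_2\rangle.$$

Insert (3.10), and decompose $\Phi$ into unit cells by a partition of unity. On the support of $\Phi$ we have $r=d(x_0,x)+O(1)$. On the cell at $x'$, the function $e_\omega$ is $e^{(i\omega-\rho)r(x')}$ times the corresponding function in a chart centered at $x'$.

Move the derivative in $\partial z$ to the other factor. This costs $O(\omega)$, which cancels the factor $\omega^{-1}$ in part (i) of Lemma 5.1. What remains on each cell is a multiple of a test function in the definition of $b_\omega$. Consequently
$$|\langle\partial_t^nPz,\partial_t^{-n}\Phi\rangle|\lesssim\mathcal K\big([v]_s\,b_\omega+\omega^{-n-1}[f]_0\big)(t_0,x_0),\tag{3.12}$$
where $\mathcal K$ is convolution with $\langle t\rangle^{-2}k_{3\rho/4}$. By (2.3), $\mathcal K$ maps $L_t^\infty L^{3/2}$ to $L_t^\infty L^3$.

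**Step 3. The remainder.** By part (ii) of Lemma 5.1 and (2.7), $|\langle z,E_1\rangle|\lesssim\omega^{-N}\varepsilon$.

Let $\beta$ be adapted to $J_\omega$ and equal to $1$ on its middle half. Then $|\langle z,E_2\rangle|=|\langle\tilde v_\beta,\partial_t^sE_2\rangle|$. Use the weight (3.7) built from $v$, with the single time $t_0$ and with $\nu=X$. Let $Z$ and $I$ be the functions of Lemma 5.1. Proposition 3.1, (3.6) and (2.7) give
$$\iint gZ|\tilde v_\beta|^2\lesssim\omega^2\Big(\varepsilon^2+\varepsilon X^\gamma\int\Theta\,\|h_0^{2-\gamma}\|_{L^2}\,dt\Big)\lesssim\omega^C\varepsilon^2.$$

On the other hand, $g^{-1}\le1+\langle t-t_0\rangle^2(h_0/X)^\gamma$. By part (iii) of Lemma 5.1,
$$\iint\frac{|\partial_t^sE_2|^2}{gZ}\lesssim\omega^{2s+2-2N/3}\Big(\int_{|\xi|\le C} I^{2N+1}d\xi+\sup_t\int_\Sigma\langle r\rangle^4I^{2N}(h_0/X)^\gamma\,d\xi\,dr\Big).$$
All powers of $I$ are integrable, and $\int(h_0/X)^3e^{2\rho r}d\xi dr\lesssim T^3$. Hölder's inequality with exponent $3/\gamma$ bounds the bracket by $C_NT^\gamma\gamma^{-9}\le C_N\omega^C$. The exponents $C$ here do not depend on $N$. By Cauchy–Schwarz, we can thus fix $N$ so that
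$$|\langle z,E_1+E_2\rangle|\lesssim\omega^{-2s-3n-3}\varepsilon.$$

This bound must still be summed in $x_0$. Integrating by parts in $t$, we also have $|\langle z,e_\omega\chi^\flat\rangle|\lesssim\omega^s[\tilde v]_0$. So in the bound for $b_\omega$ the remainder may be replaced by
$$\min\big(\omega^{-2s-3n-3}\varepsilon,\ \omega^s[\tilde v]_0\big)\le\omega^{-n-1}\varepsilon^{1/3}[\tilde v]_0^{2/3}.$$
Its $L^3$ norm is $O(\omega^{-n-1}\varepsilon)$ by (2.7). Together with (3.12), this yields
$$\|b_\omega\|_{L^\infty L^3}\lesssim X\|b_\omega\|_{L^\infty L^3}+\omega^{-n-1}(\|z\|_{0,3}+\varepsilon).$$
Since $X$ is small, (3.11) follows.

**Step 4. Recovering $z$.** Let $\theta$ be a cutoff to the cell at $(t_0,x_0)$. Apply Plancherel's theorem to $\theta z$, using the Fourier transform in $t$ and the Helgason transform in $x$. The frequencies are $\tau\in\mathbb R$ and $\lambda>0$, and the Plancherel density is $O(\langle\lambda\rangle^{n-1})$. As $z$ is real, it suffices to consider $\tau\ge0$. Fix large constants $K$ and $\omega_2\ge\omega_1$, and consider three regions.

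- The region $\tau\le\omega_2$ contributes $O(\omega_2^s[\tilde v]_0)$.
- The region $|\tau-\lambda|\ge K$ contributes at most $CK^{-1}\|(\partial_t^2+H_0)(\theta z)\|_{H^{-1}}\lesssim K^{-1}([z]_0+[v]_s^2)$.
- In the remaining region, the transform is $\langle z,e_\tau\,\theta e^{i(\lambda-\tau)r}\rangle$ in a suitable chart. It is therefore $O_K(b_\tau(t_0,x_0))$.

By Minkowski's inequality and (3.11),
$$\|z\|_{0,3}\le(CK^{-1}+C_K\omega_2^{-1})\|z\|_{0,3}+C_{K,\omega_2}\,\varepsilon.$$
Choose first $K$ and then $\omega_2$ large. We get $\|z\|_{0,3}\lesssim\varepsilon$, and hence $X\lesssim\varepsilon$. ∎

### 3.4 Limit solutions

Let $t_j\to\infty$. Let $\iota_j$ be isometries of $\mathbb H^n$ which are either all the identity or satisfy $\iota_jo\to\infty$. By Proposition 3.3, a subsequence of $v(t+t_j,\iota_jx)$ converges in $C^2_{\rm loc}$. We call its limit $U$ a *limit solution*. By Lemma 2.2,
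$$\partial_t^2U+L_\infty U=F_\infty,\qquad L_\infty\in\{L,-\Delta\},\qquad|F_\infty|\lesssim|U|^2+|\partial U|^2.\tag{3.13}$$
Moreover $U$ satisfies (2.7) and $\|U\|_{s,3}\lesssim\varepsilon$. By elliptic regularity, $v_\beta$ and $U_\beta$ lie in $L_t^\infty H^2$ for every $\beta\in C_c^\infty$. We take $\omega_1$ large enough for both choices of $L_\infty$.

**Lemma 3.1.** *If $\omega>\rho$ and $\beta\in C_c^\infty(J_\omega)$, then $U_\beta\in L_t^\infty L^{p_\omega}$, where $p_\omega=6/(3+\gamma_\omega)<2$.*

*Proof.* Constants here may depend on $\omega$ and $\beta$. Use the weight (3.7) built from $v$, with arbitrary $T$-separated times $t'_1,\dots,t'_N$. Then $\Theta\sim1$ for $|t-t'_j|\le1$. At such times,
$$g\,\frac h{1+h}\gtrsim(\nu/h_0)^\gamma\qquad\text{on }\{h_0\ge\nu\}.$$
Apply (3.1) to $v_\beta$. By (2.7), $\mathcal B\lesssim1$. By (3.6) and the bound $g\le\nu^\gamma\Theta h_0^{-\gamma}$, the other two terms are $O(\nu^\gamma N)$. Thus
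$$\sum_{j=1}^Nm_\nu(t'_j)\le C(\nu^{-\gamma}+N),\qquad m_\nu(t')=\int_{|t-t'|\le1}\int_{h_0\ge\nu}h_0^{-\gamma}|v_\beta|^2\,dx\,dt.$$
The function $m_\nu$ does not depend on the chosen times. Letting $N\to\infty$ gives $\limsup_{t'\to\infty}m_\nu(t')\le C$, with $C$ independent of $\nu$.

Now use Hölder's inequality with $\|h_0(t)\|_{L^3}\lesssim1$, and recall that $|v_\beta|\le Ch_0$. We obtain
$$\limsup_{t'\to\infty}\int_{|t-t'|\le1}\int_{|v_\beta|>C\nu}|v_\beta|^{p_\omega}\,dx\,dt\lesssim1.$$
Pass to the limit by Fatou's lemma, and let $\nu\to0$. Then $U_\beta$ is bounded in $L^{p_\omega}_{t,x}$ on unit time intervals. Its spectrum is compact, so it lies in $L_t^\infty L^{p_\omega}$. ∎

**Proposition 3.4.** *For small $\varepsilon$, every limit solution vanishes.*

*Proof.* Put $a=\|U\|_{0,3}\lesssim\varepsilon$ and $\mathcal A=\|U\|_{n+1,3}$, and suppose $a>0$. By interpolation, $\mathcal A\lesssim a^{3/4}$. Also $\|F_\infty\|_{L^\infty_tL^q_x}\lesssim\mathcal A^2$ for all $q\ge3/2$.

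Given small $\delta$ and large $\Lambda$, decompose $U$ in time frequency into the following pieces:

- a tail with spectrum in $|\tau|\ge\Lambda$;
- two pieces adapted to $[\pm\rho-\delta,\pm\rho+\delta]$;
- $O(\log(\Lambda/\delta))$ pieces adapted to intervals with centers $\omega$ and lengths $c\big||\omega|-\rho\big|$.

Here $c>0$ is a small constant depending only on $L$. Since $U$ is real, we may assume $\omega\ge0$. The tail is $O(\Lambda^{-s})$ in $\|\cdot\|_{0,3}$.

For a piece adapted to an interval $J$ with center $\omega$, we write
$$(L_\infty-\omega^2)U_\beta=(F_\infty)_\beta-(\partial_t^2+\omega^2)U_\beta.\tag{3.14}$$
For bounded $\omega$, Bernstein's inequality bounds the last term in $L_t^\infty L^q$ by $C|J|\,\|U_\beta\|_{L_t^\infty L^q}$.

**Case 1. $\omega\le\rho$.** Pair (3.14) with $U_\beta$. Use $V\ge0$, the diamagnetic inequality and (2.3). For every $t$,
$$c'\|U_\beta(t)\|_{L^{q_0}}^2+(\rho^2-\omega^2)\|U_\beta(t)\|_{L^2}^2\le C\mathcal A^4+C|J|\,\|U_\beta\|_{L_t^\infty L^2}^2.$$
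If $\omega<\rho$, then $C|J|\le\frac12(\rho^2-\omega^2)$. Taking the supremum in $t$ shows that the last term is $O(\mathcal A^4)$. Hence $\|U_\beta\|_{0,3}\lesssim\mathcal A^2$. If $\omega=\rho$, then (2.7) gives $\|U_\beta\|_{0,3}\lesssim\mathcal A^2+\delta^{1/2}$.

**Case 2. $\rho<\omega\le\omega_1$.** Let $p=p_{\omega_1}$. Since $p_\omega\le p<2$, Lemma 3.1 and (2.7) give $U_\beta\in L_t^\infty L^p$. By (3.14), $U_\beta\in L_t^\infty W^{2,p}$. Apply Proposition 3.2, and absorb the last term of (3.14) by taking $c$ small. Since $W^{2,p}\subset L^2$, we get $\|U_\beta\|_{0,3}\lesssim\mathcal A^2$, uniformly as $\omega\to\rho$.

**Case 3. $\omega>\omega_1$.** Apply Proposition 3.1 to $U_\beta$, with the weight (3.7) built from $U$ and a single time $t_0$.

We have $|\partial_tU_\beta|\lesssim h_0$ and $2-p_\omega\le2\gamma$. Therefore
$$\|g\,\partial_tU_\beta(t)\|_{L^2}^2\lesssim_\omega\big(\nu\Theta(t)^{1/\gamma}\big)^{2-p_\omega}\|\partial_tU_\beta(t)\|_{L^{p_\omega}}^{p_\omega}.$$
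By Lemma 3.1 this tends to zero as $|t|\to\infty$. So $\mathcal B=0$.

Multiply (3.1) by $\nu^{-\gamma}$ and let $\nu\to0$. By (3.6),
$$\iint\Theta h_0^{-\gamma}|U_\beta|_1^2\lesssim\omega^2\iint\Theta h_0^{2-\gamma}|U_\beta|_1<\infty.$$
By Cauchy–Schwarz, the left side is $O(\omega^4\iint\Theta h_0^{4-\gamma})$. Using $\|h_0(t)\|_{L^3\cap L^\infty}\lesssim T\mathcal A$ and $T\sim\omega^4$, we obtain
$$\int_{|t-t_0|\le1}\|U_\beta\|_{L^2}^2\,dt\lesssim\omega^4T^5\mathcal A^4.$$
Since $t_0$ is arbitrary, $\|U_\beta\|_{0,3}\lesssim\omega^{12}\mathcal A^2$.

Summing all pieces gives
$$a\lesssim\delta^{1/2}+\big(\log(1/\delta)+\Lambda^{12}\big)a^{3/2}+\Lambda^{-s}.$$
Take $\delta=a^4$ and $\Lambda=a^{-1/48}$. As $s\ge60$, we get $a\lesssim a^{5/4}$. This is impossible when $0<a\lesssim\varepsilon$ and $\varepsilon$ is small. ∎

### 3.5 Conclusion

Proposition 3.3 gives global existence and the $C^1$ bound. Suppose $|v(t_j,x_j)|\ge c>0$ for some $t_j\to\infty$. Along a subsequence, $x_j$ either converges or tends to infinity. In the first case take $\iota_j$ to be the identity, and in the second take $\iota_jo=x_j$. Either way we obtain a nonzero limit solution, contradicting Proposition 3.4.

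Thus $\|v(t)\|_{L^\infty}\to0$. Since $v$ is bounded in $C^2$, also $\|\partial v(t)\|_{L^\infty}\to0$. This proves Theorem 1.1. ∎

## 4 Proof of Theorem 1.2

Let $\phi$ be a real harmonic function on the Poincaré disk, continuous up to the boundary. Let $Q$ be its composition with a unit speed geodesic of $\mathbb H^2$. On the normal component,
$$L=-\Delta+|\nabla\phi|^2.$$
We choose $\phi$ so that $L$ has very accurate quasimodes. In this section $r=d(x,o)$.

**Step 1. A barrier.** Let $j$ be large and $\ell=j^4$. For $1\le i\le j$ put $r_i=(K+i)\ell$ and $m_i=\lfloor e^{r_i}\rfloor$, where $K$ is a large constant. In the complex coordinate $x$ of the disk define
$$\phi_j=j^{-2}\sum_{i=1}^j\operatorname{Re}x^{m_i},\qquad|\phi_j|\le j^{-1}.$$
The function $b_i=|\nabla\operatorname{Re}x^{m_i}|=\frac12m_i|x|^{m_i-1}(1-|x|^2)$ is radial. It satisfies $b_i\lesssim e^{-|r-r_i|}$, and $b_i\gtrsim1$ for $|r-r_i|\le1$. Thus
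$$|\nabla\phi_j|^2=V_j+O(e^{-\ell}),\qquad V_j=\ell^{-1}\sum_ib_i^2.$$

Let $\psi>0$ be the $L^2$-normalized Dirichlet ground state of $-\Delta+V_j$ on $B_{r_j+2\ell}$. It is radial. Write its eigenvalue as $\omega_j^2=\frac14+\lambda^2$. Testing with the spherical function of eigenvalue $\frac14$, cut off to $B_{K\ell/2}$, gives $\lambda^2\lesssim(K\ell)^{-2}$. The function $w=(\sinh r)^{1/2}\psi$ solves
$$-w''+\tilde Vw=0,\qquad\tilde V=V_j-\frac1{4\sinh^2r}-\lambda^2.$$

**Step 2. A quasimode.** Let $f$ be supported in $[r_1-\ell,r_j+2\ell]$. Apply Poincaré's inequality on intervals of length $\sim\ell$ containing the points $r_i$. For large $K$ this gives
$$\int f'^2+\tilde Vf^2\gtrsim\ell^{-2}\int f^2.$$
Use this in Agmon's identity $\int(\theta w)'^2+\tilde V(\theta w)^2=\int\theta'^2w^2$. Take $\theta$ rising linearly from $0$ to $1$ on $[r_1-\ell,r_1]$, and equal to $e^{c(r-r_1)/\ell}$ afterwards. For small $c$,
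$$\int_{r\ge r_1}e^{2c(r-r_1)/\ell}w^2\lesssim\int_{r\le r_1}w^2.\tag{4.1}$$
In particular $\int_{r\le r_1}w^2\gtrsim1$.

On $[1,r_1]$ we have $w''\le V_jw$ and $\int_1^r(r-r')V_j(r')\,dr'\lesssim\ell^{-1}$. Hence $w\lesssim\ell\,\psi(o)$ for $r\le r_1$. It follows that $\psi(o)\gtrsim\ell^{-3/2}=j^{-6}$. By Harnack's inequality the same bound holds on $B_1$.

Let $f_j$ be $\psi$ cut off smoothly between the radii $r_j+1$ and $r_j+2$. By (4.1) and elliptic estimates,
$$\|f_j\|_{H^k}\lesssim_k1,\qquad f_j\gtrsim j^{-6}\text{ on }B_1,\qquad\|(-\Delta+|\nabla\phi_j|^2-\omega_j^2)f_j\|_{L^2}\lesssim e^{-cj}.$$

**Step 3. Summation.** Let $j$ range over large powers of $2$. Each $|\nabla\phi_j|$ tends to zero at infinity, and each $f_j$ has compact support. So we can choose isometries $\iota_j$ inductively such that, for $i\ne j$,
$$|\nabla(\phi_i\circ\iota_i)|\le2^{-i}e^{-j}\quad\text{on the support of }\tilde f_j=f_j\circ\iota_j.$$
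The series $\phi=\sum_j\phi_j\circ\iota_j$ converges uniformly on the closed disk. Its sum is harmonic and continuous up to the boundary, and $\|(L-\omega_j^2)\tilde f_j\|_{L^2}\lesssim e^{-cj}$. By Duhamel's formula,
$$\|\cos(t\sqrt L)\tilde f_j-\cos(t\omega_j)\tilde f_j\|_{L^2}\lesssim|t|e^{-cj}.$$
Restricting to $0\le t\le e^{cj/2}$ and to the unit ball about $\iota_j^{-1}o$, we find
$$\|\cos(t\sqrt L)\tilde f_j\|_{L_t^pL_x^q}\gtrsim j^{-6}e^{cj/(2p)}\to\infty,$$
while $\|\tilde f_j\|_{H^k}\lesssim_k1$. ∎

## 5 Appendix

Fix a chart, and let $\Sigma=\{|\xi|\le C,\ r\ge-3\}$. The constants below do not depend on the chart or on $\omega$.

**Lemma 5.1.** *Let $N\ge1$ and $\omega\ge\omega_1$. Let $\chi$ be supported in $\{|t|\le3\}\times(\Sigma\cap\{r\le3\})$, with $|||\chi|||_l\lesssim_l\omega^{(l-l_0)_+/3}$ for all $l$. There is a function $Z$, positive on $\Sigma$ and zero elsewhere, such that $\|Z\|_{\mathcal C}\lesssim1$ and such that $I(\xi)=1+\int Z\,dr$ satisfies $\int_{|\xi|\le C}I^Md\xi\lesssim_M1$ for all $M$. There are also $\Phi,E_1,E_2$, supported in $\mathbb R\times\Sigma$, with*
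$$P\Phi=e_\omega\chi+E_1+E_2.$$
*The spectra of $\Phi$ and $E_2$ lie in the middle half of $J_\omega$, and the following hold.*

*(i) For $0\le i\le n$ we have $\partial_t^{-i}\Phi=\omega^{-1-i}e_\omega a_i$, where*
$$|||\langle t\rangle^2\langle r\rangle^{-C_N}a_i|||_l\lesssim\omega^{(l-l_0)_+/3},\qquad l\le l_0+1.$$

*(ii) $\|\partial_t^sE_1\|_{L_t^1L_x^2}\lesssim\omega^{-N}$.*

*(iii) At each point of $\Sigma$,*
$$\|\partial_t^sE_2\|_{L_t^2}+\langle r\rangle^{-2}\|\langle t\rangle^2\partial_t^sE_2\|_{L_t^\infty}\lesssim\omega^{s+1-N/3}e^{-\rho r}ZI^N.$$

*(iv) For fixed $\omega$ and $t$ bounded below, $e^{\rho r}\Phi$, $e^{\rho r}E_2$ and their derivatives decay faster than any power of $|t|+\langle r\rangle$.*

*Proof.* **Step 1. The function $Z$.** On $\Sigma$ define
$$Z(\xi,r)=e^{-r/2}+\int_{-4}^re^{-(r-r')/2}Y^*(\xi,r')\,dr',\qquad I_r(\xi)=1+\int_{-3}^rZ\,dr'.$$
Then $Y\lesssim Z\lesssim1$, and $e^{r/2}Z$ is nondecreasing in $r$.

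Vertical lines approach each other as $r$ decreases. So $Z^*$ is bounded by the same expression, with the supremum in $Y^*$ taken over larger balls. By Fubini's theorem, its integral over the box above a cube is at most a multiple of the corresponding integral for $Y$ plus the volume of the cube. Hence $\|Z\|_{\mathcal C}\lesssim1$ by (2.4). The bounds for $I$ follow from (2.5).

**Step 2. Transport estimates.** Let $\mathcal J$ be the inverse of $\nabla_r$ with zero data at $r=-3$. Suppose $f$ is supported in $\Sigma$ and $|\nabla^\alpha f|\le ZI_r^M$ for $|\alpha|\le l$. We claim that
$$|\mathcal Jf|\lesssim I_r^{M+1},\qquad|\nabla^\alpha\mathcal Jf|\lesssim ZI_r^{M+1}\quad(1\le|\alpha|\le l).\tag{5.1}$$
The first bound holds because the connection is metric. For a product $\nabla_\parallel^j$ of $j\ge1$ tangential derivatives, commutation and Lemma 2.2 give
$$(\nabla_r+j)\nabla_\parallel^j\mathcal Jf=\nabla_\parallel^jf+O\Big(Y\sum_{i<j}|\nabla_\parallel^i\mathcal Jf|\Big).$$
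Since $\int_{-3}^re^{-(r-r')}Z(r')\,dr'\le2Z(r)$, induction on $j$ proves (5.1) for these products. In any other product, commute one $\nabla_r$ to the right, where it cancels $\mathcal J$. The same proof applies to functions with values in a Hilbert space.

Put $\mathcal D=-\nabla_r^2-\sum_j\nabla_j^2+V$. By (5.1), $\mathcal D\mathcal Jf$ satisfies the hypothesis on $f$ with $(M+1,l-2)$ in place of $(M,l)$, up to a constant.

**Step 3. The beam.** For $\tau\in J_\omega$ put $\lambda=(\tau^2-\rho^2)^{1/2}$, and define
$$\chi_\tau=e^{i(\omega-\lambda)r}\hat\chi(\tau-\omega),\qquad a_\tau=-\sum_{j=0}^{N-1}(2i\lambda)^{-j-1}\mathcal J(\mathcal D\mathcal J)^j\chi_\tau,$$
where the hat denotes the Fourier transform in $t$. Conjugated by $e^{i\tau t+i\lambda r}$, the operator (2.1) acts on time-independent amplitudes as $-2i\lambda\nabla_r+\mathcal D$. The sum telescopes:
$$(-2i\lambda\nabla_r+\mathcal D)a_\tau=\chi_\tau-(2i\lambda)^{-N}(\mathcal D\mathcal J)^N\chi_\tau.$$
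Let $\beta$ be adapted to the middle half of $J_\omega$ and equal to $1$ on its middle quarter. Define
$$\Phi=\frac{e^{-\rho r}}{2\pi}\int e^{i\tau t+i\lambda r}\beta\,a_\tau\,d\tau,\qquad E_1=(\beta(D_t)-1)(e_\omega\chi),$$
$$E_2=-\frac{e^{-\rho r}}{2\pi}\int e^{i\tau t+i\lambda r}\beta\,(2i\lambda)^{-N}(\mathcal D\mathcal J)^N\chi_\tau\,d\tau.$$
Then $P\Phi=e_\omega\chi+E_1+E_2$.

We have $|\lambda-\omega|\lesssim\langle\tau-\omega\rangle$, and all derivatives of $\lambda(\tau)$ are bounded. Plancherel's theorem gives
$$\|(\tau-\omega)^i\partial_\tau^m\nabla^\alpha\chi_\tau\|_{L^2(J_\omega)}\lesssim\omega^{(i+|\alpha|-l_0)_+/3}.$$
The function $\chi_\tau$ is supported where $Z\gtrsim1$. We apply Step 2 with values in $L^2(J_\omega)$.

After $l$ differentiations, the $j$-th term of the amplitude has size
$$\omega^{-j-1}\omega^{(2j+l-l_0)_+/3}I_r^{j+1}\lesssim\omega^{-1}\omega^{(l-l_0)_+/3}\langle r\rangle^{j+1}.$$
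Multiplication by $t^2$ corresponds to $\partial_\tau^2$, which costs $\langle r\rangle^2$. This proves (i).

The integrand of $E_2$ is $O(\omega^{-N/3}ZI^N)$ in $L^2_\tau$. Plancherel's theorem gives the first term of (iii). Two derivatives in $\tau$ and Cauchy–Schwarz give the second.

Part (ii) holds because the time frequencies of $\chi$ decay rapidly beyond $\omega^{1/3}$. For (iv), the $\tau$-derivative of the phase is $t+r\tau/\lambda$. When $t$ is bounded below, it is $\gtrsim|t|+\langle r\rangle$ outside a bounded set. All $\tau$-derivatives of the amplitudes are $O_\omega(\langle r\rangle^N)$, so repeated integration by parts applies. ∎
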